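\documentclass[a4paper,oneside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\bg}{\bar g}

\title{Between internal DLA and Richardson's model:\\ exact limit shapes and the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
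We add killing to internal diffusion-limited aggregation with uniform starting points. This gives a family of undirected growth models on $\Z^d$ which tends to Richardson's model when the killing is strong. For fixed weak killing we prove that the limit shape is not a Euclidean ball in any dimension $d\ge2$. For $d\ge4$ we compute the shape exactly and show that passage times have bounded variance. For $d=2$ we show that, as the killing vanishes, passage times converge to the solution of the KPZ equation in every direction.

\bigskip

Nous ajoutons un taux de mort à l'agrégation interne à points de départ uniformes. Lorsque ce taux est petit, la forme limite n'est pas une boule, et elle est explicite en dimension $d\ge4$. Dans le plan, lorsqu'il tend vers zéro, les fluctuations convergent vers la solution de l'équation KPZ.
\end{abstract}

\section{Introduction}

\subsection{Historical introduction and motivation}

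In internal diffusion-limited aggregation (IDLA), due to Diaconis and Fulton \cite{DF}, random walks leave the origin one at a time and settle at the first vacant site they find. Lawler, Bramson and Griffeath \cite{LBG} proved that the aggregate is asymptotically a Euclidean ball. Its fluctuations are at most logarithmic \cite{AG,JLS}.

Much less is known about the model of Eden \cite{Ede} and Richardson \cite{Ric}, in which a vacant site is filled at a rate equal to its number of occupied neighbours. It has a limit shape, and three questions about it have been central.
\begin{itemize}
\item What is the shape, and is it different from a ball? Kesten \cite{Kes} showed that it is not a ball in high dimension, and the dimension has since been lowered \cite{CEG,BP}. In the plane, a recent preprint \cite{OAI} proves strict convexity and differentiability, but gives no formula.
\item Are the planar fluctuations of order $t^{1/3}$, as predicted from the equation of Kardar, Parisi and Zhang \cite{KPZ}?
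\item Can the fluctuations be bounded in high dimension?
\end{itemize}

Benjamini, Duminil-Copin, Kozma and Lucas \cite{BDKL} proposed IDLA with uniform starting points (uIDLA) as a model lying between the two. There each walk starts from a uniformly chosen occupied site. They proved that the limit shape is again a ball. In their model the particles born in the bulk far outnumber those born near the boundary, so the shape is that of IDLA.

We restore the balance by killing the walks at a rate $\ep^2$. For every $\ep>0$ only a boundary layer then contributes to the growth, and the aggregate grows linearly, like Richardson's. The case $\ep=0$ is uIDLA, and $\ep\to\infty$ gives Richardson's model. The process is a lattice counterpart of the Hele-Shaw model for tumours whose growth is inhibited by pressure \cite{PQV}. We take up the three questions above for small $\ep$.

Our starting point is that this family has an exact martingale for each target site (Lemma \ref{lem:mart}). It expresses the exponential of minus the passage time through a linear equation with multiplicative noise. Martingales built from harmonic functions are a basic tool for IDLA \cite{JLS}, and Green function martingales were recently used for the walk excited to the center \cite{BNPS}. Here they lead to the theory of linear systems \cite[Chapter IX]{Lig} and of directed polymers in weak disorder \cite{Bol}, although our model is neither linear nor directed.

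Two other lines of work are close to ours. The convex body of Theorem \ref{thm:high} also appears as the limit shape of the leaky sandpile \cite{AM,BBMR}, a deterministic model with a single source. Convergence to the KPZ equation is known for many directed models, for instance \cite{BG,AKQ}, and Dembo and Yang \cite{DY} derived a KPZ-type equation from a continuum model of Laplacian growth with smoothing. Our aggregate lives on the lattice, may have holes and overhangs, and has no height function.

\subsection{Definition of the model and statement of the main theorems}

Let $d\ge2$ and $\ep>0$, and put $q=2d/(2d+\ep^2)$. Write $\xi$ for simple random walk and $\tau_A=\inf\{n\ge0:\xi_n\notin A\}$.

\paragraph{uIDLA with killing} The aggregate $A_t$, $t\ge0$, starts from a finite nonempty set $A_0$, which is $\{0\}$ unless stated otherwise. Every occupied site emits particles at rate one. A particle instantly performs a simple random walk, and is killed with probability $1-q$ before each step. If it reaches a vacant site, it settles there. So $z\notin A$ is added to $A$ at rate
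\begin{equation}\label{eq:rate}
R_A(z)=\sum_{x\in A}\E_x\big[q^{\tau_A};\,\xi_{\tau_A}=z\big]=\sum_{n\ge1}q^n\,\P_z(\xi_1,\dots,\xi_n\in A),
\end{equation}
where the second equality is reversibility. The \emph{passage time} $T(z)$ is the time at which $z$ becomes occupied.

When $q=1$ the jump chain is uIDLA. If $z$ has $n_A(z)$ neighbours in $A$ and $\nu=q/2d$, then
\begin{equation}\label{eq:sandwich}
\nu\, n_A(z)\le R_A(z)\le \nu\, n_A(z)/(1-q).
\end{equation}
So as $q\to0$ we get Richardson's model run at speed $\nu$.

For every $\ep>0$ there is a norm $\mu$ such that $T(x)/\mu(x)\to1$ almost surely as $|x|\to\infty$ (Lemma \ref{lem:shape}). Its unit ball is the \emph{limit shape} of $A_t/t$. We compare $\mu$ with the explicit norm
\[
\|x\|=\max_{\la\in\Lambda}\la\cdot x,\qquad \Lambda=\Big\{\la\in\R^d:\ \sum_{i=1}^d(2\cosh\la_i-2)=\ep^2\Big\}.
\]
For $x\neq0$ the maximum is attained at a single point $\la(x)$, the gradient of $\|\cdot\|$ at $x$.

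\begin{theorem}\label{thm:high}
Let $d\ge4$ and $0<\ep<\ep_0(d)$. Then $\mu=\|\cdot\|$. Moreover, there are $c,C>0$, depending on $d$ and $\ep$, such that for all $x\ne0$ and $s\ge0$,
\[
\P\Big(\Big|T(x)-\|x\|-\tfrac{d-1}2\log|x|\Big|>s\Big)\le Ce^{-cs}.
\]
In particular $\sup_x\operatorname{Var}T(x)<\infty$, and almost surely, for $t$ large enough,
\[
\{x\in\Z^d:\|x\|\le t-C\log t\}\subseteq A_t\subseteq\{x\in\Z^d:\|x\|\le t+C\log t\}.
\]
\end{theorem}

\begin{theorem}\label{thm:all}
Let $d\ge2$. For all small enough $\ep>0$ the limit shape is not a Euclidean ball. More precisely, let $k>0$, with $k<4$ if $d=2$. For $\ep<\ep_0(d,k)$ and all $x\in\R^d$,
\[
\|x\|\le\mu(x)\le(1+\ep^k)\|x\|.
\]
If $d=2$, then also $\mu(x)\ge(1+c\ep^4)\|x\|$ for an absolute constant $c>0$.
\end{theorem}

Let $H(s,u)=(2\pi s)^{-1/2}e^{-u^2/2s}$, and let $W$ be white noise on $(0,\infty)\times\R$. Let $\cZ$ be the solution of the stochastic heat equation started from a Dirac mass:
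\begin{equation}\label{eq:she}
\cZ(s,u)=H(s,u)+\int_0^s\!\!\int_\R H(s-s',u-u')\,\cZ(s',u')\,W(ds'\,du').
\end{equation}
It is given by its chaos series and is almost surely positive at each point. Its logarithm is the narrow wedge solution of the KPZ equation; see \cite[Section 1.1]{ACQ}.

\begin{theorem}\label{thm:kpz}
Let $d=2$ and $A_0=\{x\in\Z^2:|x|\le1/\ep\}$. Let $(\theta,\theta^\perp)$ be any orthonormal basis, and let $y_\ep(s,u)$ be a lattice point closest to $s\ep^{-5}\theta+u\ep^{-3}\theta^\perp$. Put $c_0=\int_{|v|\le1}e^{v_1}dv$. As $\ep\to0$,
\[
\la(\theta)\cdot y_\ep(s,u)-T\big(y_\ep(s,u)\big)-\log(c_0\ep^2)\ \longrightarrow\ \log\cZ(s,u)
\]
in the sense of finite-dimensional distributions in $(s,u)\in(0,\infty)\times\R$.
\end{theorem}

Amir, Corwin and Quastel \cite[Section 1.1]{ACQ} proved that $(\log\cZ(s,0)+s/24)/(s/2)^{1/3}$ converges in law to the GUE Tracy--Widom distribution as $s\to\infty$. A diagonal argument gives the following.

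\begin{corollary}
In the setting of Theorem \ref{thm:kpz}, if $s=s_\ep\to\infty$ slowly enough and $y=y_\ep(s,0)$, then
\[
\frac{\|y\|-\log(c_0\ep^2)+s/24-T(y)}{(s/2)^{1/3}}
\]
converges in law to the GUE Tracy--Widom distribution.
\end{corollary}

\paragraph{Remarks} The formula $\mu=\|\cdot\|$ fails for large $\ep$ in every dimension. Indeed, by \eqref{eq:sandwich}, $\nu\mu$ tends to the norm of Richardson's model, so $\mu$ is of order $\ep^2$, while $\|\cdot\|$ is of order $\log\ep$. Thus for $d\ge4$ the family passes through a transition.

Our results do not settle the three questions for Richardson's model itself. In the plane, $\ep$ tends to zero as the distance grows, so we do not obtain the exponent $1/3$ at fixed $\ep$. For $d=3$ we do not decide whether $\mu=\|\cdot\|$.

\subsection{Structure of the paper}

Section \ref{sec:lemmas} collects five lemmas, among them the martingale identity and a bound on thin tentacles. Section \ref{sec:stab} shows that the martingale stays close to its mean, and that in the plane it determines the passage time. The last three sections prove the three theorems. The Green function estimates are proved in the appendix.

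\paragraph{Further notation} We put $r=1/\ep$ and $B(y,s)=\{z\in\Z^d:|z-y|\le s\}$, with $|\cdot|$ the Euclidean norm. We write $\|\cdot\|_p$ for the norm of $L^p(\P)$. Except in Lemmas \ref{lem:mart} and \ref{lem:shape}, $\ep$ is assumed small. Constants do not depend on $\ep$ unless this is indicated.

Let $\Delta f(x)=\sum_{z\sim x}(f(z)-f(x))$ and $\cL=1-\ep^{-2}\Delta$. The equation $\cL f=0$ says that $f$ is harmonic for the killed walk. It holds for $f(x)=e^{\pm\la\cdot x}$ when $\la\in\Lambda$. Define
\[
g(x)=(1-q)\sum_{n\ge0}q^n\P_0(\xi_n=x),\qquad U_A(y)=\sum_{x\in A}g(y-x).
\]
The \emph{potential} $U_A(y)\in[0,1]$ is the probability that a killed walk from $y$, if never stopped, dies in $A$. We have $\cL g=\one_{\{0\}}$ and $\cL U_A=\one_A$.

\section{Preliminary lemmas}\label{sec:lemmas}

We use two constructions of the process. In the first, every site carries a Poisson process of killed paths. This couples all initial sets and preserves inclusion, so the process is \emph{monotone}.

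In the second, $(E_z)$ are independent exponential variables of mean one, and $z\notin A_0$ is added when $\int_0^tR_{A_s}(z)\,ds$ reaches $E_z$. For finitely supported $a_z>-1$, the density
\begin{equation}\label{eq:tilt}
\cE=\prod_z(1+a_z)e^{-a_zE_z}
\end{equation}
then defines a law under which each rate $R_A(z)$ is multiplied by $1+a_z$.

The first lemma is a uniform Ornstein--Zernike estimate, of the kind studied in \cite{MS,LS}. Put
\[
\bg(x)=\ep^d(1+\|x\|)^{-(d-1)/2}e^{-\|x\|},\qquad \Gamma_y(x)=\|x\|-\la(y)\cdot x\ge0,
\]
where $\la(0)$ is an arbitrary point of $\Lambda$.

\begin{lemma}\label{lem:green}
\begin{itemize}
\item[(a)] On the unit sphere, $\ep^{-1}\|\cdot\|$ and its first three derivatives differ from those of $|\cdot|$ by $O(\ep^2)$. Also $|\la|\le\ep$ on $\Lambda$, and $\Gamma_\theta(x)\ge c\ep|x|\,\big|x/|x|-\theta\big|^2$ for unit vectors $\theta$.
\item[(b)] We have $g\ge c\bg$ everywhere, $g(x)\le C\bg(x)$ for $|x|\ge r$, and $\sum_xg(x)^2\le C\ep^2$.
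\item[(c)] Uniformly as $\ep\to0$ and $\ep|x|\to\infty$, we have $g(x)\sim\frac12\ep^d(2\pi\ep|x|)^{-(d-1)/2}e^{-\|x\|}$.
\end{itemize}
\end{lemma}

For $\gamma\in[0,\frac12]$ we set
\[
w(x)=\bg(x)e^{\gamma\|x\|},\qquad w_A(y)=\sum_{x\in A}w(y-x),\qquad
\beta=\ep^2+\ep^d\int_0^\infty\frac{e^{-\gamma s}\,ds}{(1+s)^{(d-1)/2}}.
\]
The functions $\bg$, $w$ and $w_A$ change by at most a factor $C_L$ over distance $Lr$. The dimension enters our results through $\beta$.

\begin{lemma}\label{lem:conv}
Let $y,z\in\Z^d$, and let $x$ be whichever of $z$ and $y-z$ is smaller for $\|\cdot\|$. Then
\begin{equation}\label{eq:point}
\bg(y-z)w(z)\le Cw(y)\,\ep^d(1+\|x\|)^{-(d-1)/2}\,e^{-\gamma\|x\|-(\Gamma_y(z)+\Gamma_y(y-z))/2}.
\end{equation}
Moreover, for every finite set $A$,
\begin{equation}\label{eq:conv}
\sum_zg(y-z)^2w_A(z)^2\le C\beta\,w_A(y)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $D=\|z\|+\|y-z\|-\|y\|=\Gamma_y(z)+\Gamma_y(y-z)$. The exponential factor in $\bg(y-z)w(z)/w(y)$ equals $e^{-\gamma\|y-z\|-(1-\gamma)D}$. The larger of $z$ and $y-z$ has norm at least $\|y\|/2$. This gives \eqref{eq:point}.

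By Minkowski's inequality it suffices to prove \eqref{eq:conv} for $A=\{0\}$. The terms with $|y-z|<r$ contribute at most $C\ep^2w(y)^2$. For the others we use $g\le C\bg$ and \eqref{eq:point}, and compare the sum over $x$ with an integral in polar coordinates, $s=\ep|x|$. By Lemma \ref{lem:green}(a) they contribute at most
\begin{equation}\label{eq:polar}
Cw(y)^2\,\ep^d\int_0^\infty e^{-\gamma s}\int_{S^{d-1}}e^{-cs|\omega-\theta|^2}\,d\omega\,ds,
\end{equation}
where $\theta$ is the direction of $y$. The inner integral is at most $C(1+s)^{-(d-1)/2}$.
\end{proof}

We come to the identity on which the paper rests. For $z\notin A_0$ define the martingale
\[
\eta_z(t)=e^{-T(z)}\one_{\{T(z)\le t\}}-\int_0^{t\wedge T(z)}e^{-s}R_{A_s}(z)\,ds.
\]
For $y\in\Z^d$ put
\begin{equation}\label{eq:M}
M^y_t=U_{A_0}(y)+\sum_{z\notin A_0}g(y-z)\,\eta_z(t),\qquad G(y)=M^y_\infty .
\end{equation}

\begin{lemma}\label{lem:mart}
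Let $\ep>0$. The process $M^y$ is a martingale with no negative jumps, bounded in every $L^p$. Its quadratic variation is $\sum_{z\notin A_0}g(y-z)^2e^{-2T(z)}\one_{\{T(z)\le t\}}$. Moreover,
\begin{equation}\label{eq:key}
e^{-t}U_{A_t}(y)\le M^y_t\quad\text{for all $t$, with equality for }t\le T(y).
\end{equation}
\end{lemma}

\begin{proof}
No two sites are added at the same time. This gives the quadratic variation, which is at most $1$.

The process $q^ng(y-\xi_n)$ is a bounded supermartingale, and it is a martingale until $\xi$ hits $y$. Stop it at $\tau_A$ and sum over starting points in $A$. By \eqref{eq:rate},
\[
\sum_{z\notin A}R_A(z)g(y-z)\le U_A(y),\quad\text{with equality if }y\notin A.
\]
Finally,
\[
e^{-t}U_{A_t}(y)=M^y_t+\int_0^te^{-s}\Big(\sum_{z\notin A_s}R_{A_s}(z)g(y-z)-U_{A_s}(y)\Big)ds.\qedhere
\]
\end{proof}

At time $T(y)$ the identity reads $M^y_{T(y)}=e^{-T(y)}U_{A_{T(y)}}(y)$. To use it we need to know that the potential at $y$ is not small at that time. That is, $y$ should not be reached by a thin tentacle. For IDLA such estimates are in \cite{JLS,AG}; see also \cite[Lemma 2.5]{BDKL}. Here a tentacle can feed itself, and the weight $e^{-2\sigma}$ below compensates for this.

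\begin{lemma}\label{lem:thin}
For all $a\in(0,1]$ and $\eta>0$ there is $b>0$ with the following property. Suppose $A_0\cap B(y,2ar)=\emptyset$, and let $\sigma$ be the first time at which $A_t$ meets $B(y,ar)$. Then
\[
\E\big[e^{-2\sigma};\ |A_\sigma\cap B(y,2ar)|\le br^d\big]\le\eta .
\]
\end{lemma}

\begin{proof}
There is $C_0\ge1$ such that, for any $v\ge1$ and any set $V$ of at most $v$ sites,
\begin{equation}\label{eq:exit}
\E_x\exp\big(|\xi_{\tau_V}-x|/(C_0v^{1/d})\big)\le2 .
\end{equation}
Indeed, $\P_x(\xi_n\in V)\le Cvn^{-d/2}$, so the Markov property gives $\P_x(\tau_V>sv^{2/d})\le Ce^{-cs}$. The walk travels distance $sv^{1/d}$ within $sv^{2/d}$ steps with probability at most $Ce^{-cs}$. Together these give \eqref{eq:exit}.

For $k\ge0$ put
\[
D_k=B(y,(1+2^{-k})ar),\qquad v_k=4^{-dk}br^d,\qquad\zeta_k=\inf\{t:|A_t\cap D_k|>v_k\}.
\]
On the event in the lemma, $\sigma<\zeta_0$. Also $\zeta_k\le\sigma$ as soon as $v_k<1$. Hence $\zeta_{k+1}\le\sigma<\zeta_k$ for some $k$ with $v_k\ge1$.

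Fix such a $k$. Let $h=2^{-k-1}ar$ be the gap between the radii of $D_{k+1}$ and $D_k$, and put
\[
\ell=C_0v_k^{1/d}\ge1,\qquad \kappa=e^{-h/2\ell}=\exp\big(-a2^k/(4C_0b^{1/d})\big).
\]
We take $b$ so small that $\kappa\le\frac12$ for all $k$. Define
\[
\rho(z)=\big(|z-y|-(1+2^{-k-1})ar\big)_+,\qquad\varphi=(e^{-\rho/\ell}-\kappa)_+ .
\]
The support of $\varphi$ is $D'=\{\rho<h/2\}$.

Let $A$ satisfy $|A\cap D_k|\le v_k$, and put $u(x)=\E_x[q^{\tau_A}\varphi(\xi_{\tau_A})]$. Start the walk at $x\in D'$, and let $x'$ be its exit point from $A\cap D_k$. If $x'\in D_k$, then $x'=\xi_{\tau_A}$. Otherwise $|x'-x|\ge h/2\ge\rho(x)$. In both cases $\varphi(\xi_{\tau_A})\le e^{(|x'-x|-\rho(x))/\ell}$. So \eqref{eq:exit} gives
\[
u(x)\le2e^{-\rho(x)/\ell}=2\varphi(x)+2\kappa\qquad(x\in D').
\]
A walk started outside $D'$ enters it at a point where $e^{-\rho/\ell}\le e\kappa$. If $\tau'$ is the hitting time of $D'$, we conclude that for every $x$,
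\[
u(x)\le2\varphi(x)+6\kappa\,\E_x[q^{\tau'}].
\]
By Lemma \ref{lem:green}(b), $U_{B(y,2r)}\ge c$ on $D'$. Hence $\E_x[q^{\tau'}]\le CU_{B(y,2r)}(x)$, and the sum of this over $x$ is at most $Cr^d$. With $\Phi(A)=\sum_{x\in A}\varphi(x)$ we get
\[
\sum_{z\notin A}R_A(z)\varphi(z)=\sum_{x\in A}u(x)\le2\Phi(A)+C\kappa r^d .
\]
Thus $e^{-2t}(\Phi(A_t)+C\kappa r^d)$, stopped at $\zeta_k$, is a supermartingale. We have $\Phi(A_0)=0$ and $\Phi(A_{\zeta_{k+1}})\ge v_{k+1}/2$. Therefore
\[
\E\big[e^{-2\zeta_{k+1}};\zeta_{k+1}<\zeta_k\big]\le C\,4^{dk}b^{-1}\exp\big(-a2^k/(4C_0b^{1/d})\big).
\]
The sum over $k$ tends to zero with $b$.
\end{proof}

The last lemma is the shape theorem. Its concentration step is an exponential version of an argument of Aldous \cite{Ald}.

\begin{lemma}\label{lem:shape}
Let $\ep>0$ and $A_0=\{0\}$. There is a norm $\mu\ge\|\cdot\|$ such that $\E T(x)/\mu(x)\to1$ and, almost surely, $T(x)/\mu(x)\to1$ as $|x|\to\infty$. It satisfies $\mu(x)\le|x|_1/\nu$.
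\end{lemma}

\begin{proof}
Let $m(x)=\E T(x)$. It is symmetric. It is subadditive by monotonicity and the strong Markov property, and $m(x)\le|x|_1/\nu$ by \eqref{eq:sandwich}. So $m(x)=\mu(x)+o(|x|)$ for a seminorm $\mu$.

Since $q^ne^{\la\cdot\xi_n}$ is a martingale for $\la\in\Lambda$, we have $g(x)\le g(0)e^{-\|x\|}$. By \eqref{eq:key},
\begin{equation}\label{eq:first}
\E e^{-T(x)}\le g(x)/g(0)\le e^{-\|x\|}.
\end{equation}
Jensen's inequality now gives $\mu\ge\|\cdot\|$.

Let $\phi(A)$ be the mean of $T(x)$ for the process started from $A$. For $z\notin A$ adjacent to $A$, put $\delta_z=\phi(A)-\phi(A\cup\{z\})$. Waiting for $z$ to be filled and using monotonicity shows that $0\le\delta_z\le1/\nu$. Conditioning on the first jump shows that $\sum_zR_A(z)\delta_z=1$ when $x\notin A$.

For $|\alpha|\le\nu$ it follows that $\exp(\alpha(t+\phi(A_t))-\alpha^2t/\nu)$, stopped at $T(x)$, is a supermartingale. Here we used $e^{-s}\le1-s+s^2$ for $|s|\le1$. Thus $\E e^{(\alpha-\alpha^2/\nu)T(x)}\le e^{\alpha m(x)}$. Taking $\alpha$ small and of either sign gives
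\[
\P\big(|T(x)-m(x)|>\delta m(x)\big)\le2e^{-c_{\delta,\ep}m(x)}.
\]
The Borel--Cantelli lemma finishes the proof.
\end{proof}

\section{Stability of the potential}\label{sec:stab}

\subsection{Moment bounds}

Let $\sigma(y)$ be the first time at which $A_t$ meets $B(y,r)$. Put $S(y)=e^{-\sigma(y)}$, so that $e^{-T(y)}\le S(y)\le1$.

\begin{proposition}\label{prop:mom}
For every $p\ge2$ there are $\beta_p,C_p>0$ such that the following holds when $\beta\le\beta_p$. Let $A_0$ be finite and nonempty, and put $K=1+\max\{1/w_{A_0}(y):\operatorname{dist}(y,A_0)\le3r\}$. Then for all $y$,
\[
\|S(y)\|_p\le C_pK\,w_{A_0}(y),\qquad\Big\|\sup_t|M^y_t-M^y_0|\Big\|_p\le C_pK\sqrt\beta\,w_{A_0}(y).
\]
\end{proposition}

\begin{proof}
Fix $\delta>0$. Put $\tilde w=w_{A_0}+\delta$ and $J=\sup_y\|S(y)\|_p/\tilde w(y)$, which is finite. We use the Burkholder--Davis--Gundy and Minkowski inequalities, then \eqref{eq:conv} and $\sum g^2\le C\ep^2$. This gives
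\begin{equation}\label{eq:bdg}
\Big\|\sup_t|M^y_t-M^y_0|\Big\|_p\le C_p\Big(\sum_zg(y-z)^2\|S(z)\|_p^2\Big)^{1/2}\le C_p\sqrt\beta\,J\tilde w(y).
\end{equation}

If $\operatorname{dist}(y,A_0)\le3r$, then $\|S(y)\|_p\le1\le K\tilde w(y)$. Suppose now that $\operatorname{dist}(y,A_0)>3r$, so that $M_0^y\le C\tilde w(y)$. Fix $\eta>0$, and take $b$ from Lemma \ref{lem:thin} with $a=1$. Let $F$ be the event that $|A_{\sigma(y)}\cap B(y,2r)|>br^d$.

On $F$ we have $U_{A_{\sigma(y)}}(y)\ge cb$ by Lemma \ref{lem:green}(b). So $S(y)\le\sup_tM_t^y/(cb)$ by \eqref{eq:key}.

To treat $F^c$, let $\sigma'$ be the first time at which $A_t$ meets $B(y,3r)$. Each new site is adjacent to the aggregate, so $B(y,2r)$ is still empty at that time. The strong Markov property and Lemma \ref{lem:thin} give $\E[S(y)^p;F^c]\le\eta\,\E e^{-p\sigma'}$. The ball $B(y,3r)$ is covered by boundedly many balls $B(y',r)$ with $y'\in B(y,3r)$. Hence $\|e^{-\sigma'}\|_p\le CJ\tilde w(y)$.

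Altogether,
\[
J\le K+Cb^{-1}\big(1+C_p\sqrt\beta\,J\big)+C\eta^{1/p}J.
\]
Choose first $\eta$ and then $\beta_p$ so that the total coefficient of $J$ on the right is at most $\frac12$. Then $J\le C_pK$. Insert this in \eqref{eq:bdg} and let $\delta\to0$.
\end{proof}

For any initial set we have $K\le C\ep^{-d}$. For $A_0=B(0,r)$ we have $K\le C$. In that case we write $U=U_{A_0}$, and Lemma \ref{lem:green}(b) gives
\begin{equation}\label{eq:ball}
U(y)\asymp\ep^{-d}\bg(y),\qquad w_{A_0}(y)\asymp\ep^{-d}w(y)\asymp U(y)e^{\gamma\|y\|}.
\end{equation}

\subsection{Flatness of the planar front}

In this subsection $d=2$. We show that the potential at $y$ is close to $\frac12$ when $y$ is filled, as it would be on the edge of a half-plane. The first step is a deterministic comparison for an obstacle problem. For the role of obstacle problems in IDLA, see \cite{LP}.

\begin{lemma}\label{lem:flat}
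For $a\in(0,\frac14]$ and $b>0$ there are $\alpha,L>0$ such that the following holds for all small $\ep$. Let $\la\in\Lambda$, $A\subset\Z^2$ and $y\in\Z^2$, and put $f(z)=U_A(y)e^{-\la\cdot(z-y)}$. Suppose that
\[
U_A\le f+\alpha\ \text{ on }B(y,Lr),\qquad U_A\ge f-\alpha\ \text{ on }B(y,Lr)\setminus A,
\]
and that $|A\cap B(y,2ar)|>br^2$. Then $|2U_A(y)-1|\le5a$.
\end{lemma}

\begin{proof}
Write $f=\frac12e^{-h}$, where $h(z)=h_0+\la\cdot(z-y)$. Let $\chi(s)=(\cosh s-1)\one_{\{s>0\}}$ and
\[
V=\tfrac12e^{-h}-\chi(-h)=1-\tfrac12e^{h}+\chi(h).
\]
Then $0\le V\le\min(f,1)$. Since $\cL e^{\pm h}=0$ and $|\la|\le\ep$, we have $\cL V=1$ where $h\le-\ep$, and $\cL V=0$ where $h\ge\ep$.

Also $\cL V\le1$ everywhere. Where $h\le0$ this follows from the second expression for $V$. Where $h\ge0$, the first expression gives $\cL V\le\ep^{-2}\sum_i(\cosh\la_i-1)=\frac12$.

Put $D=U_A-V$, so that $\cL D=\one_A-\cL V$, and let $z\in B(y,Lr)$.
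\begin{itemize}
\item If $D(z)>\alpha+\ep^2$, then $\chi(-h(z))>\ep^2$. So $h(z)<-\ep$ and $\cL D(z)\le0$.
\item If $D(z)<-\alpha$, then $U_A(z)<f(z)-\alpha$. So $z\in A$ and $\cL D(z)\ge0$.
\end{itemize}
Hence both $(D-\alpha-\ep^2)_+$ and $(-D-\alpha)_+$ are subharmonic for the killed walk in $B(y,Lr)$. Both are at most $1$. The killed walk makes $4r^2$ steps on average, so by Doob's inequality it travels distance $(L-1)r$ with probability at most $4/(L-1)^2$. Therefore
\[
|D|\le\omega:=\alpha+\ep^2+4/(L-1)^2\quad\text{on }B(y,r).
\]

At $y$ we have $D(y)=\chi(-h_0)$. So $h_0\ge-a$ if $\omega\le a^2/2$.

Suppose that $h_0>5a$. For $\ep\le a$ we then have $\cL D=\one_A$ on $B(y,4ar)$. Take $\psi\ge0$ equal to $1$ on $B(y,2ar)$, supported in $B(y,3ar)$, and with $|\cL\psi|\le Ca^{-2}$. Then
\[
|A\cap B(y,2ar)|\le\sum\psi\,\cL D=\sum D\,\cL\psi\le C\omega r^2.
\]
This is a contradiction if $C\omega<b$. Thus $-a\le h_0\le5a$, and $2U_A(y)=e^{-h_0}$.
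\end{proof}

From now on, when $d=2$ and $A_0=B(0,r)$, the weight $w$ is by default taken with $\gamma=\kappa\ep^4$. Then $\beta\le\ep^2+C\kappa^{-1/2}$, and we fix $\kappa$ so large that Proposition \ref{prop:mom} applies with $p=4$. Thus
\begin{equation}\label{eq:four}
\|S(z)\|_4+\Big\|\sup_tM_t^z\Big\|_4\le CU(z)e^{\gamma\|z\|}\qquad(z\in\Z^2).
\end{equation}

\begin{proposition}\label{prop:CH}
Let $d=2$, $A_0=B(0,r)$ and $K_0\ge1$. As $\ep\to0$, uniformly over $y$ with $K_0^{-1}\le\ep^4\|y\|\le K_0$,
\[
\big\|e^{-T(y)}-2G(y)\big\|_2=o(U(y)).
\]
\end{proposition}

\begin{proof}
Fix $L$. Constants may depend on $K_0$ and $L$. Put $\la=\la(y)$ and $t_0=\|y\|-1/\ep$. Note that $U(y)\ge c\ep^2e^{-\|y\|}$. We write $o_\P$ for convergence to zero in probability.

\emph{Step 1: the potential at time $t_0$.} By \eqref{eq:four},
\[
\P(T(x)\le t_0)\le Ce^{t_0}U(x)e^{\gamma\|x\|}.
\]
Call $x$ \emph{far} if $\|y-x\|\ge1/(2\ep)$. For each of the $O(\ep^{-4})$ other sites, this probability is at most $Ce^{-1/(2\ep)}$. So with probability tending to one, all sites of $A_{t_0}$ are far. On this event $T(y)>t_0$, and
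\[
M^z_{t_0}=e^{-t_0}\sum_{x\in A_{t_0}}g(z-x)\qquad(z\in B(y,Lr)).
\]

Call a far site $x$ \emph{good} if the directions of $y-x$ and $y$ differ by at most $\ep^{1/4}$. By Lemma \ref{lem:green}(a) and (c), uniformly over good $x$ and $z\in B(y,Lr)$,
\[
g(z-x)=(1+o(1))\,e^{-\la\cdot(z-y)}g(y-x).
\]
For the other far sites, $g(z-x)\le C\bg(y-x)$ and $\Gamma_y(y-x)\ge c\ep^{1/2}\|y-x\|$. By \eqref{eq:point} and \eqref{eq:ball}, their expected contribution to $\max_zM^z_{t_0}$ is at most
\[
CU(y)\sum_{\|x'\|\ge1/(2\ep)}\ep^2e^{-c\ep^{1/2}\|x'\|}=o(U(y)).
\]
Since $\E M^y_{t_0}=U(y)$, we obtain
\begin{equation}\label{eq:step1}
\max_{z\in B(y,Lr)}\big|M^z_{t_0}-e^{-\la\cdot(z-y)}M^y_{t_0}\big|=o_\P(U(y)).
\end{equation}

\emph{Step 2: the noise after time $t_0$.} Let $z\in B(y,Lr)$. The quadratic variation of $M^z$ after time $t_0$ is
\[
\sum_xg(z-x)^2e^{-2T(x)}\one_{\{T(x)>t_0\}}.
\]
The sites with $\|x-y\|>2/\ep$ contribute at most $Ce^{-2t_0-3/\ep}\le C\ep^{3/2}U(y)^2$.

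For the remaining sites we use \eqref{eq:four} and the proof of Lemma \ref{lem:conv}. The integral \eqref{eq:polar} now runs only over $s\le C/\ep$. So their contribution has $L^2$ norm at most $C\ep^{3/2}U(y)^2$.

Hence $\|\sup_{t\ge t_0}|M^z_t-M^z_{t_0}|\|_4\le C\ep^{3/4}U(y)$. A union bound over the $O(\ep^{-2})$ sites $z$, together with \eqref{eq:step1}, gives
\begin{equation}\label{eq:step2}
|G(y)-M^y_{T(y)}|+\max_{z\in B(y,Lr)}\big|M^z_{T(y)}-e^{-\la\cdot(z-y)}M^y_{T(y)}\big|=o_\P(U(y)).
\end{equation}
In particular, by \eqref{eq:four}, $\|G(y)-M^y_{T(y)}\|_2=o(U(y))$.

\emph{Step 3: conclusion.} Let $A=A_{T(y)}$. By \eqref{eq:key},
\[
e^{-T(y)}-2M^y_{T(y)}=e^{-T(y)}\big(1-2U_A(y)\big),
\]
and the last factor is at most $1$ in absolute value. Fix $a\in(0,\frac14]$. Take $b$ from Lemma \ref{lem:thin} with $\eta=a^2$, and then $\alpha,L$ from Lemma \ref{lem:flat}. Consider three events.
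\begin{itemize}
\item $F_1$ is the event that $|A\cap B(y,2ar)|\le br^2$. Restart the process at time $\sigma(y)$ and apply Lemma \ref{lem:thin}. This gives $\|e^{-T(y)}\one_{F_1}\|_2\le a\|S(y)\|_2\le CaU(y)$.
\item $F_2$ is the event that $e^{-T(y)}\le aU(y)$. Here $\|e^{-T(y)}\one_{F_2}\|_2\le aU(y)$.
\item $F_3$ is the event that the left side of \eqref{eq:step2} exceeds $\alpha aU(y)$. By \eqref{eq:four} and H\"older's inequality, $\|e^{-T(y)}\one_{F_3}\|_2=o(U(y))$.
\end{itemize}
Outside these events, $|e^{T(y)}M^z_{T(y)}-U_A(y)e^{-\la\cdot(z-y)}|\le\alpha$ on $B(y,Lr)$. By \eqref{eq:key}, $U_A(z)\le e^{T(y)}M^z_{T(y)}$, with equality for $z\notin A$. So Lemma \ref{lem:flat} applies and gives $|1-2U_A(y)|\le5a$.

We conclude that $\|e^{-T(y)}-2G(y)\|_2\le(Ca+o(1))U(y)$, where $C$ depends only on $K_0$. Let $a\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:high}}

Let $d\ge4$ and take $\gamma=0$. Then $\beta\le C\ep^2$. Fix $\ep$ so small that Proposition \ref{prop:mom} applies with $p=2$. In this section constants depend on $\ep$. By Lemma \ref{lem:green}(b),
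\[
-\log g(x)=\|x\|+\tfrac{d-1}2\log|x|+O(1)\qquad(x\ne0).
\]
So it suffices to bound both tails of $T(x)+\log g(x)$. The remaining claims then follow, using the Borel--Cantelli lemma for the inclusions.

\subsection{Outer bound}

By \eqref{eq:first} and Markov's inequality, $\P(T(x)+\log g(x)\le-s)\le e^{-s}/g(0)$.

\subsection{Inner bound}

We restart the martingale each time it is halved. A similar device is used by Junk \cite{Jun} for polymers.

Start the process from any finite nonempty set $A\not\ni x$. Since $w_A\le CU_A$, Proposition \ref{prop:mom} shows that the martingale $X_t=M^x_{t\wedge T(x)}/U_A(x)$ satisfies $\E X_\infty^2\le C_1$. The constant $C_1$ does not depend on $A$ or $x$.

Stop $X$ when it reaches $\frac12$, and let $F$ be the event that this never happens. Since $X_0=1$ and $X$ has no negative jumps,
\[
\tfrac12=\E\big[X_\infty-\tfrac12;F\big]\le\sqrt{C_1\P(F)}.
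\]
So $\P(F)\ge1/(4C_1)$.

Now start from $\{0\}$. Up to time $T(x)$ we have $M^x_t=e^{-t}U_{A_t}(x)$. We may therefore apply the above, with the strong Markov property, at the successive times at which $M^x$ reaches $2^{-j}g(x)$. This gives
\[
\P\big(M^x_{T(x)}<2^{-j}g(x)\big)\le\big(1-1/(4C_1)\big)^j .
\]
Since potentials are at most $1$, we have $e^{-T(x)}\ge M^x_{T(x)}$. Hence
\[
\P\big(T(x)+\log g(x)>j\log2\big)\le\big(1-1/(4C_1)\big)^j.
\]
This proves Theorem \ref{thm:high}.\qed

\section{Proof of Theorem \ref{thm:all}}

\subsection{Inner bound}

Choose $k'>k$, with $k'<4$ if $d=2$, and take $\gamma=\ep^{k'}$. Then $\beta\le\ep^c$ for some $c>0$. Constants may depend on $k'$. Let $x\in\R^d$ satisfy $\|x\|=1/\gamma$, and let $y$ be a closest lattice point. Start the process from $B(0,r)$, and let $\tilde T$ be the time at which $B(y,r)$ is completely filled.

For $z\in B(y,r)$ and any fixed $p$, Proposition \ref{prop:mom} and \eqref{eq:ball} give
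\[
\P\big(M^z_{T(z)}<U(z)/2\big)\le C_p\beta^{p/2}.
\]
On the complementary event, $e^{-T(z)}\ge U(z)/2\ge c\gamma^{(d-1)/2}e^{-\|y\|}$. Hence
\[
\P\big(\tilde T>\|y\|+C\log(1/\ep)\big)\le C_p\ep^{-d}\beta^{p/2}.
\]
By \eqref{eq:sandwich}, $\|\tilde T\|_2\le\ep^{-C}$. Taking $p$ large, we get $\E\tilde T\le\|y\|+C\log(1/\ep)$.

Fill the balls $B(jy,r)$, $j=0,1,2,\dots$, one after another. Monotonicity shows that $\mu(y)\le\E\tilde T$. Since $\mu(x-y)\le C$, for small $\ep$ we obtain
\[
\mu(x)\le\big(1+C\gamma\log(1/\ep)\big)\|x\|\le(1+\ep^k)\|x\| .
\]
By homogeneity this holds for all $x$. The inequality $\mu\ge\|\cdot\|$ is part of Lemma \ref{lem:shape}.

We now show that the shape is not a ball. For $\theta=d^{-1/2}(1,\dots,1)$,
\[
\|e_1\|=\operatorname{arccosh}\Big(1+\frac{\ep^2}2\Big)=\ep-\frac{\ep^3}{24}+O(\ep^5),
\]
\[
\|\theta\|=\sqrt d\,\operatorname{arccosh}\Big(1+\frac{\ep^2}{2d}\Big)=\ep-\frac{\ep^3}{24d}+O(\ep^5).
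\]
With $k=3$ it follows that $\mu(e_1)<\mu(\theta)$ for small $\ep$.

\subsection{Outer bound in the plane}

Let $d=2$ and $A_0=\{0\}$. We combine the genealogy of \cite{BDKL} with the change of measure and coarse graining used by Lacoin \cite{Lac} for polymers.

Give the origin the trivial path $\omega_0$. When a particle born at $x$ settles at $z$, let $\omega_z$ be $\omega_x$ followed by the path of that particle. For a path $\omega$ with $m$ steps put $\pi(\omega)=(q/4)^m$.

For a finite set $D$ and $a\in[0,\frac12]$, let $\Q$ be the law in which every way of filling a site of $D$ has its rate multiplied by $1-a$. By \eqref{eq:tilt} and the Cauchy--Schwarz inequality, for every event $F$,
\begin{equation}\label{eq:cs}
\P(F)\le(1-a^2)^{-|D|/2}\Q(F)^{1/2}\le e^{a^2|D|}\Q(F)^{1/2}.
\end{equation}
We claim that for a path $\omega$ from $0$ to $y$ inside $D$,
\begin{equation}\label{eq:path}
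\Q\big(T(y)\le t,\ \omega_y=\omega\big)\le e^{(1-a)t}\pi(\omega).
\end{equation}
Let $Y_t$ be the sum of $\pi(\omega)/\pi(\omega_x)$ over those $x\in A_t$ for which $\omega_x$ is an initial segment of $\omega$. A particle from such an $x$ can produce a new term in at most one way. It must follow the continuation $\omega'$ of $\omega$ up to its first vacant site. This happens at rate $(1-a)\pi(\omega')$, and adds $\pi(\omega)/(\pi(\omega_x)\pi(\omega'))$ to $Y$. So $e^{-(1-a)t}Y_t$ is a $\Q$-supermartingale started at $\pi(\omega)$. On the event in \eqref{eq:path} we have $Y_t\ge1$, and the claim follows.

For $L\ge1$ to be chosen, put
\[
n=\lceil L\ep^{-6}\rceil,\qquad a=(\ep n^{3/2})^{-1/2},\qquad t=(1+a/2)\|y\|,\qquad N=\lceil20\ep^{-2}\|y\|\rceil .
\]
We let $|y|\to\infty$ with $\ep$ fixed. By \eqref{eq:path} with no change of measure, paths with more than $N$ steps contribute at most $e^tq^N/(1-q)$ to $\P(T(y)\le t)$. This tends to zero.

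Let $\P^\la$ be the law of the walk that takes the step $e$ with probability $(q/4)e^{\la(y)\cdot e}$. Its mean step $v$ satisfies $|v|\le\ep$. A path from $0$ to $y$ has $\pi(\omega)=e^{-\|y\|}\P^\la(\omega)$.

Cut a path with $m\le N$ steps into blocks of $n$ steps, the last one possibly shorter. Let $j_i\ge1$ be the least integer such that $|\omega(l)-\omega(in)-(l-in)v|\le j_i\sqrt n$ throughout block $i$. The \emph{type} of the path consists of $m$, the numbers $j_i$, and the squares of the grid $\sqrt n\,\Z^2$ containing the points $\omega(in)$. We use three facts.
\begin{itemize}
\item By Hoeffding's maximal inequality, a type has $\P^\la$-probability at most $\prod_iCe^{-cj_i^2}$.
\item Given one square and $j_i$, there are at most $Cj_i^2$ choices for the next square.
\item All paths of a given type lie in a set $D$ with $|D|\le C\sum_i(\ep n+j_i\sqrt n)j_i\sqrt n$. So $a^2|D|\le C\sum_i(j_i+\ep^2j_i^2)$.
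\end{itemize}
Apply \eqref{eq:cs} and \eqref{eq:path} to each type, with its own set $D$, and sum over types. Since $(1-a)t-\|y\|\le-a\|y\|/2$, we get for small $\ep$
\[
\P(T(y)\le t)\le o(1)+(N+1)\,C_2^{\,N/n+1}\,e^{-a\|y\|/4},
\]
where $C_2$ is an absolute constant. Now $N/n\le21L^{-1}\ep^4\|y\|$ and $a\ge\frac12L^{-3/4}\ep^4$. So for a large absolute constant $L$ the right side tends to zero. By Lemma \ref{lem:shape}, $\mu\ge(1+a/2)\|\cdot\|$. This completes the proof of Theorem \ref{thm:all}.\qed

\section{Proof of Theorem \ref{thm:kpz}}

Let $\la=\la(\theta)$, and take $\gamma=\kappa\ep^4$ as in \eqref{eq:four}. Give each site $z$ the coordinates $[z]=(\ep^5z\cdot\theta,\ \ep^3z\cdot\theta^\perp)$, so that a site has area $\ep^8$. Let $\mathbb H=(0,\infty)\times\R$, and write $*$ for space-time convolution on $\mathbb H$. Put
\[
Z(y)=\frac{e^{\la\cdot y-T(y)}}{c_0\ep^2},\qquad\cG(y)=\frac{2e^{\la\cdot y}G(y)}{c_0\ep^2},\qquad k(x)=2\ep^{-4}g(x)e^{\la\cdot x}.
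\]

Suppose that $[y]\to(s,u)\in\mathbb H$. Lemma \ref{lem:green}(a) and Taylor's formula give $\Gamma_\theta(y)\to u^2/2s$. So Lemma \ref{lem:green}(c) and Proposition \ref{prop:CH} give
\begin{equation}\label{eq:lim}
\begin{gathered}
k(y)\to H(s,u),\qquad\E\cG(y)=\frac{\ep^2}{c_0}\sum_{x\in A_0}k(y-x)e^{\la\cdot x}\to H(s,u),\\
\|Z(y)-\cG(y)\|_2\to0 .
\end{gathered}
\end{equation}
These limits are uniform on compact subsets of $\mathbb H$. Moreover, by \eqref{eq:four},
\begin{equation}\label{eq:apriori}
\limsup\|\cG(y)\|_2\le Ce^{\kappa s}H(s,u).
\end{equation}
It therefore suffices to show that $\cG$ converges to $\cZ$. We identify the limit from its second moment and its correlations with the noise.

\subsection{The second moment}

\begin{lemma}\label{lem:second}
If $[y]\to(s,u)\in\mathbb H$, then $\limsup\E\cG(y)^2\le\E\cZ(s,u)^2$.
\end{lemma}

\begin{proof}
Let $m(s,u)$ be the supremum of $\limsup\E\cG(y)^2$ over all sequences with $\ep\to0$ and $[y]\to(s,u)$. This function is upper semicontinuous, and $m\le Ce^{2\kappa s}H^2$ by \eqref{eq:apriori}. By Lemma \ref{lem:mart},
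\[
\E\cG(y)^2=(\E\cG(y))^2+\ep^8\sum_{z\notin A_0}k(y-z)^2\,\E Z(z)^2 .
\]
By \eqref{eq:four} and \eqref{eq:ball}, the term indexed by $z$ is at most $Cg(y-z)^2w(z)^2/w(y)^2$. The terms with $|y-z|<r$ add up to $O(\ep^2)$.

Let $x$ be the smaller of $z$ and $y-z$, as in Lemma \ref{lem:conv}. For $\delta>0$ consider the conditions
\[
\delta\le\ep^5|x|\le1/\delta,\qquad\big|x/|x|-y/|y|\big|\le\ep^2/\delta .
\]
We bound the other terms violating them by restricting the integral \eqref{eq:polar} accordingly. They add up to at most $C\sqrt\delta+Ce^{-c/\delta}+o(1)$.

For the terms satisfying the conditions, $[z]$ stays in a compact subset of $(0,s)\times\R$. There \eqref{eq:lim} and the reverse Fatou lemma apply to the Riemann sum. Letting $\delta\to0$, we obtain
\[
m\le H^2+H^2*m .
\]
The series $\sum_{n\ge1}(H^2)^{*n}$ converges to $\E\cZ^2$, by the chaos expansion of \eqref{eq:she}. Iterate the inequality $n$ times. The remainder at $(s,u)$ is at most $Ce^{2\kappa s}(H^2)^{*(n+1)}(s,u)$, which tends to zero. So $m\le\E\cZ^2$.
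\end{proof}

\subsection{Correlations with the noise}

Let $f$ be continuous with compact support in $\mathbb H$. Let $\cE_\ep(f)$ be the density \eqref{eq:tilt} with $a_z=\ep^4f([z])$, and put $\cE(f)=\exp(W(f)-\frac12\int f^2)$. We have
\[
\log\cE_\ep(f)=\sum_za_z(1-E_z)-\frac12\sum_za_z^2+o(1).
\]
By the central limit theorem, the variables $\cE_\ep(f)$ converge jointly in law to the variables $\cE(f)$. A direct computation also gives
\begin{equation}\label{eq:cov}
\E[\cE_\ep(f)\cE_\ep(f')]=\prod_z\frac{(1+a_z)(1+a_z')}{1+a_z+a_z'}\ \longrightarrow\ e^{\int ff'}=\E[\cE(f)\cE(f')].
\end{equation}

\begin{lemma}\label{lem:S}
If $[y]\to(s,u)\in\mathbb H$, then $\E[\cG(y)\cE_\ep(f)]\to m_f(s,u):=\E[\cZ(s,u)\cE(f)]$.
\end{lemma}

\begin{proof}
By \eqref{eq:she} and the Cameron--Martin formula, $m_f=H+H*(fm_f)$. The function $m_f$ is continuous on $\mathbb H$, and $|m_f|\le e^{s\sup|f|}H$.

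Let $\Q$ be the law with density $\cE_\ep(f)$. Under $\Q$ the site $z$ is filled at rate $(1+a_z)R_A(z)$. Therefore
\[
\E_\Q\,\eta_z(\infty)=\frac{a_z}{1+a_z}\,\E_\Q\,e^{-T(z)} .
\]
The series \eqref{eq:M} converges in $L^2(\P)$, hence in $L^1(\Q)$. So
\[
\E_\Q\cG(y)=\E\cG(y)+\ep^8\sum_zk(y-z)\frac{f([z])}{1+a_z}\,\E_\Q Z(z).
\]
By \eqref{eq:lim}, \eqref{eq:apriori} and \eqref{eq:cov}, $\E_\Q Z(z)=\E_\Q\cG(z)+o(1)=O(1)$, uniformly for $[z]$ in the support of $f$.

Consider the terms for which the first coordinate of $[y-z]$ is at most $\delta$. For these, either $|y-z|\le2\delta\ep^{-5}$, or $(y-z)\cdot\theta\le-\delta\ep^{-5}$. In the second case $k(y-z)$ is exponentially small in $1/\ep$. In the first case, Lemma \ref{lem:green} and polar coordinates give
\[
\ep^8\sum_{|x|\le2\delta\ep^{-5}}k(x)\le2\ep^4+C\ep^4\int_0^{C\delta\ep^{-4}}ds\le C\delta+o(1).
\]
The remaining terms form a Riemann sum to which \eqref{eq:lim} applies.

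Let $e(s,u)$ be the supremum of $\limsup|\E_\Q\cG(y)-m_f(s,u)|$ over all sequences with $\ep\to0$ and $[y]\to(s,u)$. Letting $\delta\to0$, we obtain $e\le H*(|f|e)$. Also $e\le Ce^{Cs}H$ by \eqref{eq:apriori}. Iterating gives $e\le Ce^{Cs}H\,(s\sup|f|)^n/n!$ for every $n$. So $e=0$.
\end{proof}

\subsection{Conclusion}

The variables $\cE(f)$ span a dense subspace of the square integrable functions of $W$. Given $(s,u)$ and $\delta>0$, choose a finite combination $Y=\sum_ic_i\cE(f_i)$ with $\|\cZ(s,u)-Y\|_2\le\delta$. Put $Y_\ep=\sum_ic_i\cE_\ep(f_i)$. Expanding the square and using Lemma \ref{lem:second}, Lemma \ref{lem:S} and \eqref{eq:cov}, we get
\[
\limsup_{\ep\to0}\big\|\cG(y_\ep(s,u))-Y_\ep\big\|_2^2\le\|\cZ(s,u)-Y\|_2^2\le\delta^2 .
\]
Do this for each of finitely many points $(s,u)$. The variables $Y_\ep$ converge jointly in law to the variables $Y$, and $\delta$ is arbitrary. So the variables $\cG(y_\ep(s,u))$ converge jointly in law to $\cZ(s,u)$. By \eqref{eq:lim}, so do the variables $Z(y_\ep(s,u))$. The limits are positive, and taking logarithms proves Theorem \ref{thm:kpz}.\qed

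\appendix
\section*{Appendix: Proof of Lemma \ref{lem:green}}

(a) The surface $\ep^{-1}\Lambda$ is defined by $\sum_i\ep^{-2}(2\cosh\ep v_i-2)=1$. The left side equals $|v|^2+O(\ep^2)$, together with its derivatives, on compact sets. The implicit function theorem gives the first claim. The bound $|\la|\le\ep$ follows from $2\cosh s-2\ge s^2$.

For $x/|x|$ near $\theta$, the lower bound on $\Gamma_\theta$ follows from Taylor's formula. For other directions it follows by comparison with $|x|-\theta\cdot x=\frac12|x|\,|x/|x|-\theta|^2$.

(b) and (c). Let $h_t^\la$ be the law at time $t$ of the walk that jumps by $\pm e_i$ at rate $e^{\pm\la_i}$. Its velocity is $v=(2\sinh\la_i)_i$, and its covariance per unit time is $\operatorname{diag}(2\cosh\la_i)$.

Fourier inversion gives, uniformly for $|\la|\le2$, the local central limit theorem and the bound $h^\la_t\le C(1\wedge t^{-d/2})$. Tilting once more by a vector of length at most one, we get for $|\la|\le1$
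\[
h_t^\la(x)\le C(1\wedge t^{-d/2})\exp\Big(-c\min\Big\{\frac{|x-vt|^2}t,\ |x-vt|\Big\}\Big).
\]

We have $g(x)=\ep^2\int_0^\infty e^{-\ep^2t}h_t^0(x)\,dt$. Hence
\[
\sum_xg(x)^2=\ep^4\int_0^\infty te^{-\ep^2t}h^0_t(0)\,dt\le C\ep^2 .
\]

For $\la\in\Lambda$ we have $e^{\la\cdot x-\ep^2t}h_t^0(x)=h_t^\la(x)$. Take $\la=\la(x)$. Then $v$ points in the direction of $x$, and $\omega:=r|v|=2+O(\ep^2)$. With $\rho=\ep|x|$ and $t=r^2s$,
\[
g(x)e^{\|x\|}=\int_0^\infty h^\la_{r^2s}(x)\,ds,\qquad|x-vt|=r|\rho-\omega s| .
\]

Let $\rho\ge1$. By the tail bound, the range $s\le\rho/4$ contributes at most $C\ep^de^{-c\rho}$. For $s\ge\rho/4$ the integrand is at most
\[
C\ep^d\rho^{-d/2}\exp\big(-c(\rho-\omega s)^2/(\rho+s)\big).
\]
This gives $g\le C\bg$. It also shows that the range $|s-\rho/\omega|>K\sqrt\rho$ contributes at most $\delta_K\,\ep^d\rho^{-(d-1)/2}$ for large $\rho$, where $\delta_K\to0$ as $K\to\infty$.

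The local limit theorem on the range $\rho/\omega\le s\le\rho/\omega+\sqrt\rho$ gives $g\ge c\bg$ for $\rho\ge1$. For $\rho\le1$ we apply it on $1\le s\le2$ instead. Finally, as $\ep\to0$ and $\rho\to\infty$, it gives
\[
g(x)e^{\|x\|}\sim\ep^d(2\pi\rho)^{-d/2}\int_\R e^{-2s^2/\rho}\,ds=\tfrac12\ep^d(2\pi\rho)^{-(d-1)/2}.
\]
This proves (c).\qed

\begin{thebibliography}{99}\small
\bibitem{AKQ} T. Alberts, K. Khanin, J. Quastel, The intermediate disorder regime for directed polymers in dimension $1+1$. Ann. Probab. 42 (2014).
\bibitem{Ald} D. Aldous, Weak concentration for first passage percolation times on graphs and general increasing set-valued processes. arXiv:1604.06418.
\bibitem{AM} I. Alevy, S. Mkrtchyan, The limit shape of the leaky Abelian sandpile model. arXiv:2010.01946.
\bibitem{ACQ} G. Amir, I. Corwin, J. Quastel, Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. Comm. Pure Appl. Math. 64 (2011).
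\bibitem{AG} A. Asselah, A. Gaudilli\`ere, Sublogarithmic fluctuations for internal DLA. Ann. Probab. 41 (2013).
\bibitem{BBMR} T. Ballu, C. Boutillier, S. Mkrtchyan, K. Raschel, Limit shape of the leaky Abelian sandpile model with multiple layers. arXiv:2501.12664.
\bibitem{BDKL} I. Benjamini, H. Duminil-Copin, G. Kozma, C. Lucas, Internal diffusion-limited aggregation with uniform starting points. arXiv:1707.03241.
\bibitem{BG} L. Bertini, G. Giacomin, Stochastic Burgers and KPZ equations from particle systems. Comm. Math. Phys. 183 (1997).
\bibitem{BP} Q. Bertrand, J. Pertinand, Dimension improvement in Dhar's refutation of the Eden conjecture. Phys. Lett. A 382 (2018).
\bibitem{Bol} E. Bolthausen, A note on the diffusion of directed polymers in a random environment. Comm. Math. Phys. 123 (1989).
\bibitem{BNPS} A. Bou-Rabee, T.-M. Nguyen, Y. Peres, A. Singh, Limit shapes for centrally excited walks. arXiv:2610.10162.
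\bibitem{CEG} O. Couronn\'e, N. Enriquez, L. Gerin, Construction of a short path in high-dimensional first passage percolation. Electron. Commun. Probab. 16 (2011).
\bibitem{DY} A. Dembo, K. Yang, KPZ-type equation from growth driven by a non-Markovian diffusion. arXiv:2311.16095.
\bibitem{DF} P. Diaconis, W. Fulton, A growth model, a game, an algebra, Lagrange inversion, and characteristic classes. Rend. Sem. Mat. Univ. Pol. Torino 49 (1991).
\bibitem{Ede} M. Eden, A two-dimensional growth process. Proc. Fourth Berkeley Symposium, vol. IV (1961).
\bibitem{JLS} D. Jerison, L. Levine, S. Sheffield, Logarithmic fluctuations for internal DLA. J. Amer. Math. Soc. 25 (2012).
\bibitem{Jun} S. Junk, New characterization of the weak disorder phase of directed polymers in bounded random environments. Comm. Math. Phys. 389 (2022).
\bibitem{KPZ} M. Kardar, G. Parisi, Y.-C. Zhang, Dynamic scaling of growing interfaces. Phys. Rev. Lett. 56 (1986).
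\bibitem{Kes} H. Kesten, Aspects of first passage percolation. Lecture Notes in Math. 1180 (1986).
\bibitem{Lac} H. Lacoin, New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$. Comm. Math. Phys. 294 (2010).
\bibitem{LBG} G. Lawler, M. Bramson, D. Griffeath, Internal diffusion limited aggregation. Ann. Probab. 20 (1992).
\bibitem{LP} L. Levine, Y. Peres, Scaling limits for internal aggregation models with multiple sources. J. Anal. Math. 111 (2010).
\bibitem{Lig} T. Liggett, Interacting Particle Systems. Springer (1985).
\bibitem{LS} Y. Liu, G. Slade, Crossover from subcritical to critical decay: random walk, self-avoiding walk, percolation. arXiv:2605.15545.
\bibitem{MS} E. Michta, G. Slade, Asymptotic behaviour of the lattice Green function. arXiv:2101.04717.
\bibitem{OAI} OpenAI, Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint (2026), github.com/openai/math.
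\bibitem{PQV} B. Perthame, F. Quir\'os, J. L. V\'azquez, The Hele-Shaw asymptotics for mechanical models of tumor growth. Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{Ric} D. Richardson, Random growth in a tessellation. Proc. Cambridge Philos. Soc. 74 (1973).
\end{thebibliography}

\end{document}
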